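\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\EE{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cK{{\mathcal K}}
\def\Sol{{\rm Sol}}
\def\Nil{{\rm Nil}}
\def\SL{\widetilde{{\rm SL}}_2}
\def\Ric{{\rm Ric}}
\def\Area{{\rm Area}}
\def\e{\epsilon}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title{On the pinching problem for the eight geometries\\
---Anosov flows and metrics close to Sol}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and main results}

A pinching theorem says that a manifold whose curvature is close to that of a
model space has the topology of a quotient of the model. The sphere theorem is
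the classical case. Min-Oo and Ruh \cite{MR1,MR2} treated symmetric spaces, and
Katsuda \cite{Ka} treated locally homogeneous spaces under bounds on diameter
and volume. For a noncompact model such global bounds cannot always be dropped:
Gromov and Thurston \cite{GT} showed this for hyperbolic space in every
dimension at least four. In dimension three, the hyperbolic pinching theorem
holds with no global bound, by geometrization \cite{Pe}. This leaves the same
question for the other Thurston geometries. Must a closed $3$-manifold which is
locally close to one of them be geometric? If not, what does the pinching say
about its topology?

We answer the first question for all eight geometries. For six of them we also
characterize the manifolds which occur. The main case is Sol, where the answer
is dynamical: a manifold can be pinched around Sol exactly when it carries an
Anosov flow, possibly without a global direction of time.

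Fix a standard metric and a base point $o$ on each of the eight geometries $X$.
Throughout, $M$ is a closed connected smooth $3$-manifold.

\begin{defi}\label{def:pinch}
A metric $g$ on $M$ is $\e$-pinched around $X$ if for each $p\in M$ there is a
linear isometry $I:T_oX\to T_pM$ with
\[
\sum_{j=0}^{2}\,\bigl|I^*\nabla^j\Ric_g-\nabla^j\Ric_X\bigr|\leq\e .
\]
We call $M$ pinchable around $X$ if it has such a metric for every $\e>0$.
\end{defi}

Nothing is assumed about diameter, volume or injectivity radius.

The Ricci eigenvalues of Sol are $-2,0,0$. For a metric pinched around Sol, the
lowest eigenvalue therefore defines a line field, which we call the \emph{Ricci
line field}. A smooth line field is called \emph{Anosov} if its lift to the
double cover which orients it is tangent to an Anosov flow.

\begin{theo}\label{th:sol}
There is a universal constant $\e_0>0$ such that the following are equivalent.
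\begin{enumerate}
\item $M$ has a metric which is $\e_0$-pinched around $\Sol$.
\item $M$ carries an Anosov line field.
\item $M$ is pinchable around $\Sol$.
\end{enumerate}
The Ricci line field of any metric as in (1) is Anosov. Conversely, for every
$\e>0$, every Anosov flow on $M$ is orbit equivalent to a flow along the Ricci
line field of an $\e$-pinched metric.
\end{theo}

\begin{rem}
If $H^1(M;\ZZ/2)=0$, then (2) just says that $M$ carries an Anosov flow. Thus
Goodman's hyperbolic manifolds \cite{Go} are pinchable around $\Sol$, while the
Weeks manifold, which has $H_1=(\ZZ/5)^2$ and no taut foliation \cite{CD}, has
no $\e_0$-pinched metric. Hozoori \cite{Ho} characterized Anosov flows in
dimension three by contact and symplectic geometry. Theorem \ref{th:sol} gives
a characterization by curvature alone.
\end{rem}

To construct the metrics, we must make the rates of expansion and contraction
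of a given flow nearly constant and nearly equal.

\begin{theo}\label{th:rates}
Let $\phi$ be a smooth Anosov flow on $M$, transitive or not, and let $\eta>0$.
Then $\phi$ is orbit equivalent to a smooth Anosov flow $\psi$ on $M$ such that,
for some continuous norms on the unstable and stable bundles,
\begin{equation}\label{eq:rates}
e^{1-\eta}\leq \|D\psi_1|_{E^u}\|,\ \|D\psi_{-1}|_{E^s}\|\leq e^{1+\eta}
\qquad\mbox{at every point.}
\end{equation}
\end{theo}

\begin{rem}
For transitive flows, Theorem \ref{th:rates} follows from Asaoka's volume
preserving models \cite{As} and a time change as in Parry \cite{Pa}. See also
the recent flexibility results of Gu and Shi \cite{GS}, which concern
transitive flows as well. The non-transitive case is the new one. There $\eta$
cannot be $0$, since $\psi_1$ would then preserve a continuous volume form and
every point would be non-wandering. The idea of using measures on the leaves as
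new coordinates is due to Cawley \cite{Ca} and Asaoka \cite{As}. Our addition is
a construction of such measures across the wandering set, at an arbitrarily
small cost in the exponent.
\end{rem}

The eight geometries now fall into three classes.

\begin{theo}\label{th:eight}
After decreasing $\e_0$, the following holds for orientable $M$.
\begin{enumerate}
\item If $M$ has a metric $\e_0$-pinched around $S^3$ or $\HH^3$, then $M$ has
that geometry. It has a metric $\e_0$-pinched around $S^2\times\RR$ if and only
if it has geometry $S^3$ or $S^2\times\RR$, and it is then pinchable around
$S^2\times\RR$.
\item Every $M$ is pinchable around $\EE^3$ and around $\Nil$.
\item Let $X$ be $\Sol$, $\HH^2\times\RR$ or $\SL$. If $M$ has a metric
$\e_0$-pinched around $X$, then $M$ is aspherical. For every $\e>0$, some
non-geometric $M$ has a metric $\e$-pinched around $X$.
\end{enumerate}
In particular, pinching around $X$ forces a manifold to be geometric exactly
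when $X$ is $S^3$, $S^2\times\RR$ or $\HH^3$.
\end{theo}

\begin{rem}
The statements on $S^3$ and $\HH^3$ are due to Hamilton \cite{Ham} and Perelman
\cite{Pe}, and (2) is a standard rescaling. We include them to complete the
list. For $\HH^2\times\RR$, asphericity under an additional diameter bound is a
case of the theorem of Fukaya and Yamaguchi \cite{FY} on almost nonpositive
curvature. For $\HH^2\times\RR$ and $\SL$ we do not determine which aspherical
manifolds occur; see Section \ref{sec:future}.
\end{rem}

\section{Basic geometry and dynamics}

\subsection{Curvature in a moving frame}\label{sec:frames}

Let $E_0,E_1,E_2$ be a local orthonormal frame, with
$[E_i,E_j]=\sum_k c_{ij}^kE_k$. By Koszul's formula, the components of
$\nabla^j\Ric$ are universal polynomials in the structure functions $c_{ij}^k$
and their derivatives along the frame, of order at most $j+1$. So a metric is
pinched around a Lie group once its structure functions are close to those of
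the group, up to three derivatives.

We use the metric $dt^2+e^{2t}dx^2+e^{-2t}dy^2$ on Sol. Its frame
$\partial_t,\ e^{-t}\partial_x,\ e^{t}\partial_y$ satisfies
\begin{equation}\label{eq:sol}
[E_0,E_1]=-E_1,\qquad [E_0,E_2]=E_2,\qquad [E_1,E_2]=0 .
\end{equation}
We have $\Ric=-2\,dt^2$, and $\xi=\partial_t$ satisfies
\begin{equation}\label{eq:solxi}
\nabla\xi=D:={\rm diag}(0,1,-1),\qquad \nabla_\xi(\nabla\xi)=0 .
\end{equation}
The isometry $(t,x,y)\mapsto(-t,y,x)$ reverses $\xi$. We also write $X_\tau$
for $\RR^3$ with the metric
\begin{equation}\label{eq:xtau}
dr^2+\cosh^2 r\,dx^2+(dz+\tau\sinh r\,dx)^2 .
\end{equation}
Then $X_0=\HH^2\times\RR$ and $X_1=\SL$.

In each of $\Sol$, $X_\tau$ and $S^2\times\RR$, the Ricci tensor has exactly one
simple eigenvalue. A sufficiently pinched metric has a corresponding unit
eigenvector field $\xi$, defined up to sign. A simple eigenvector depends
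smoothly on the matrix. Hence, in the frame of Definition \ref{def:pinch}, the
tensors $\xi,\nabla\xi,\nabla^2\xi$ are within $O(\e)$ of those of the model.

\subsection{Anosov flows}

For a nonsingular $C^1$ vector field $V$ on a closed manifold $N$, the
derivative of the flow acts on the normal bundle $TN/\RR V$. We use the
following standard facts; \cite{FH} is a general reference.

\begin{itemize}
\item[(A1)] The flow is Anosov if and only if its action on the normal bundle
is uniformly hyperbolic \cite{Do}.
\item[(A2)] Anosov vector fields form a $C^1$ open set, on which the stable and
unstable bundles vary continuously. Nearby fields are orbit equivalent by a
homeomorphism close to the identity.
\item[(A3)] The non-wandering set of a smooth Anosov flow is a finite disjoint
union of basic sets. The topological entropy is the largest of their entropies.
A basic set which is an attractor is a union of unstable leaves and has
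positive entropy. The union of the basins of the attractors is open and dense
\cite{BR}.
\end{itemize}

An Anosov line field on $M$ gives a double cover $N\to M$, with deck
transformation $\sigma$, and a smooth Anosov flow $\phi$ on $N$ such that
\begin{equation}\label{eq:rev}
\sigma\circ\phi_t=\phi_{-t}\circ\sigma .
\end{equation}
An Anosov flow on $M$ is the case $N=M\sqcup M$, with time reversed on the
second copy. We always work in this setting. Note that $\sigma$ exchanges stable
and unstable leaves.

\subsection{The Margulis measures of an attractor}

An \emph{unstable arc} is an arc in a strong unstable leaf. A homeomorphism
$h:I\to I'$ between unstable arcs is a \emph{stable holonomy with lag} $\theta$
if $\theta:I\to\RR$ is continuous and
\begin{equation}\label{eq:lag}
d\bigl(\phi_t h(p),\,\phi_{t+\theta(p)}p\bigr)\leq Ce^{-\kappa t}
\qquad (p\in I,\ t\geq0)
\end{equation}
for some $C,\kappa>0$. Local projections along weak stable leaves are examples,
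and so is $\phi_s$, with lag $s$. Stable holonomies can be composed and
inverted, and their lags add.

\begin{theo}[Bowen--Marcus \cite{BM}; see also \cite{Cl}]\label{th:margulis}
Let $\Lambda$ be an attractor of entropy $1$. There is a family $m$ of Borel
measures on the strong unstable leaves in $\Lambda$, finite on compact arcs and
positive on open arcs, such that
\begin{equation}\label{eq:margulis}
h^*m=e^{\theta}m
\end{equation}
for every stable holonomy $h$ between arcs of $\Lambda$.
\end{theo}

This is usually stated for the maps $\phi_s$ and for local projections. The
general case follows: given $p$, the map
$\phi_t\circ h\circ\phi_{-t-\theta(p)}$ is a local projection near
$\phi_{t+\theta(p)}p$ when $t$ is large.

\section{Proof of Theorem \ref{th:rates}}\label{sec:rates}

Fix $(N,\sigma,\phi)$ as in (\ref{eq:rev}), and $0<\eta<1/10$. The involution
$\sigma$ permutes the basic sets and preserves their entropies. Multiply the
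generator of $\phi$ by a smooth positive $\sigma$-invariant function which
equals $1/h_{\rm top}(\phi|_\Lambda)$ near each basic set $\Lambda$ of positive
entropy. After this time change, every attractor has entropy $1$, and
$h_{\rm top}(\phi)=1$.

\subsection{Measures across the wandering set}

Let $\cA$ be the union of the attractors and $\cB$ its basin. Choose a compact
forward invariant neighborhood $\cK\subset\cB$ of $\cA$. Choose a smooth function
$b:N\to[0,1]$ with $b=0$ near $\cA$ and $b=1$ outside $\cK$.

\begin{prop}\label{prop:measure}
There is a family $\mu$ of non-atomic Borel measures on all strong unstable
leaves, finite on compact arcs and positive on open arcs, with the following
property. For every stable holonomy $h$ with lag $\theta$ we have
$h^*\mu=e^{c}\mu$, where $c$ is the continuous function
\begin{equation}\label{eq:cocycle}
c(p)=\int_0^{\theta(p)}\bigl(1+\eta\, b(\phi_tp)\bigr)dt
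+\eta\int_0^\infty\bigl(b(\phi_{t+\theta(p)}p)-b(\phi_th(p))\bigr)dt .
\end{equation}
\end{prop}

\begin{proof}
We first extend $m$ to $\cB$. The forward orbit of $p\in\cB$ approaches $\cA$,
and $\cA$ is a union of unstable leaves. So a small unstable arc around $p$ has
a stable holonomy $h$ to an arc in $\cA$. Define $m=e^{-\theta}h^*m$ on that
small arc. By Theorem \ref{th:margulis} this does not depend on $h$, and
(\ref{eq:margulis}) now holds for all arcs in $\cB$.

Each point of $\cK$ has a neighborhood whose unstable plaques are all sent into
one compact arc of $\cA$ by stable holonomies of bounded lag. By compactness,
\begin{equation}\label{eq:massK}
m(J\cap\cK)\leq C\,(1+{\rm length}\,J)
\qquad\mbox{for every unstable arc } J .
\end{equation}
In particular $m$ has no atoms. Indeed, the flow would carry an atom into $\cK$
while multiplying its mass by $e^t$.

The measure $m$ may be infinite near $N\setminus\cB$, so we damp it. Put
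\[
T(p)=\int_0^\infty b(\phi_tp)\,dt\quad(p\in\cB),\qquad \mu=e^{-\eta T}m,
\]
and give $N\setminus\cB$ measure zero. The function $T$ is finite and continuous
on $\cB$. The set $\cB$ is open, dense and a union of weak stable leaves. It
therefore meets every open unstable arc, and $\mu$ is positive on such arcs.

Stable holonomies preserve $\cB$, and on $\cB$ we have
$h^*\mu=e^{\theta+\eta(T-T\circ h)}\mu$. This exponent equals the right side of
(\ref{eq:cocycle}). By (\ref{eq:lag}), that expression converges uniformly on
the whole arc, including the points outside $\cB$. So $c$ is continuous.

It remains to show that $\mu(I)<\infty$ for every short arc $I$. Fix
$\delta_0,\delta>0$ such that points at leaf distance exactly $\delta_0$ are at
distance at least $\delta$ in $N$. Let $I$ have length at most $\delta_0$. Take
points spaced by $\delta_0$ along $\phi_nI$. Any two of their preimages in $I$
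are at leaf distance exactly $\delta_0$ at some time in $[0,n]$. So these
preimages form an $(n,\delta)$-separated set for the flow. Since
$h_{\rm top}(\phi)=1$, it follows that
\begin{equation}\label{eq:length}
{\rm length}\,\phi_nI\leq C_\eta\, e^{(1+\eta/2)n}.
\end{equation}
Let $I_n$ be the set of $p\in I$ for which $n\geq 0$ is the first integer with
$\phi_np\in\cK$. These sets partition $I\cap\cB$. As $\cK$ is forward
invariant, $T\geq n-1$ on $I_n$. By (\ref{eq:massK}) and (\ref{eq:length}),
\[
\mu(I_n)\leq e^{-\eta(n-1)}e^{-n}\,m(\phi_nI\cap\cK)\leq C'_\eta\,e^{-\eta n/2}.
\]
The sum over $n$ converges.
\end{proof}

On strong stable leaves we use the measures $\sigma_*\mu$. They have the same
properties for the reversed flow, with $b\circ\sigma$ in place of $b$.

\subsection{A new differentiable structure}

Given $p\in N$, take short unstable and stable arcs $I^u,I^s$ through $p$. For
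$q$ near $p$, project $q$ to $I^u$ along its weak stable plaque, and let $x(q)$
be the signed $\mu$-length from $p$ to this projection. Define $y(q)$ in the
same way from $I^s$ and $\sigma_*\mu$. The map $z=(x,y)$ is constant along local
orbits, and is a topological chart on any small transverse disc. By Proposition
\ref{prop:measure}, two such maps are locally related by
\begin{equation}\label{eq:diag}
(x,y)\mapsto\bigl(f_1(x),f_2(y)\bigr),
\end{equation}
where $f_1$ and $f_2$ are $C^1$ diffeomorphisms.

\begin{lem}\label{lem:atlas}
There are a $C^1$ structure on the topological manifold $N$ and a continuous
time change $\phi'$ of $\phi$ with the following properties. The flow $\phi'$
is $C^1$ and nonsingular, the maps $z$ are $C^1$ submersions, and $\sigma$ is
$C^1$ and reverses $\phi'$.
\end{lem}

\begin{proof}
Cover $N$ by finitely many small flow boxes $U_i=\phi_{(-a,a)}(D_i)$, with
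transverse coordinates $z_i$ as above and time coordinates $t_i$. Let
$\chi\geq0$ be continuous and even, with support $[-a',a']\subset(-a,a)$. Let
$\beta_i\geq0$ be $C^1$ functions of $z_i$ with compact support in $D_i$. We
choose these data to be permuted by $\sigma$, and such that
\[
v=\sum_i\beta_i(z_i)\,\chi(t_i)>0\qquad\mbox{on } N .
\]
Put $G(t)=\int_0^t\chi$ and $S_i=\phi_{[-a',a']}({\rm supp}\,\beta_i)$. For
$q\in N$, choose a neighborhood which lies in $U_i$ when $q\in U_i$, and misses
$S_i$ otherwise. On it define
\[
s=\sum_{i:\;q\in U_i}\beta_i(z_i)\,G(t_i).
\]
The derivative of $s$ along $\phi$ is $v>0$. So $(z,s)$ is a topological chart
near $q$.

On an overlap, two such functions $s$ differ by terms $\pm\beta_i(z_i)G(t_i)$
evaluated on $U_i\setminus S_i$. There each term is locally either zero or a
constant multiple of $\beta_i(z_i)$. Hence the transition maps have the form
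$(z,s)\mapsto(f(z),\,s+r(z))$, with $f$ as in (\ref{eq:diag}) and $r$ of class
$C^1$. Let $\phi'$ be translation in $s$. In corresponding charts, $\sigma$ is
the map $(x,y,s)\mapsto(y,x,-s)$.
\end{proof}

By (\ref{eq:diag}), the normal bundle of $\phi'$ splits into two continuous
invariant lines $E^u=\RR\partial_x$ and $E^s=\RR\partial_y$. Define
$|\partial_x|=e^{-c(q)}$ at $q$, where $c$ belongs to the projection from the
unstable arc through $q$ to $I^u$. This is the norm given by $\mu$, so it does
not depend on the chart. It is continuous by (\ref{eq:cocycle}). Define the norm
on $E^s$ by symmetry. Apply (\ref{eq:cocycle}) with $h=\phi_t$. Along the orbit
segment from $q$ to $\phi_tq$, the norms on $E^u$ and $E^s$ are multiplied by
\begin{equation}\label{eq:exact}
\exp\int_0^t\bigl(1+\eta\,b(\phi_uq)\bigr)du
\qquad\mbox{and}\qquad
\exp\Bigl(-\int_0^t\bigl(1+\eta\,b(\sigma\phi_uq)\bigr)du\Bigr).
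\end{equation}

\subsection{Return to a smooth flow}

\begin{prop}\label{prop:smooth}
There are a smooth structure on $N$ for which $\sigma$ is smooth, and a smooth
Anosov vector field $Z$ with $\sigma_*Z=-Z$, whose flow $\psi$ satisfies
(\ref{eq:rates}) with $4\eta$ in place of $\eta$. On each component of $N$, the
flow $\psi$ is orbit equivalent to $\phi$.
\end{prop}

\begin{proof}
Give the $C^1$ manifold $N/\sigma$ a compatible smooth structure, and lift it to
$N$. The generator of $\phi'$ need only be continuous. We improve it by
averaging, as in Hart \cite{Har}. Embed $N$ smoothly in a Euclidean space so
that $\sigma$ is the restriction of a linear isometry, and let $\pi$ be the
nearest point projection to $N$. For small $\delta>0$, the map
\[
\Phi(q)=\pi\Bigl(\frac1{2\delta}\int_{-\delta}^{\delta}\phi'_t(q)\,dt\Bigr)
\]
is $C^1$ close to the identity. So it is a $C^1$ diffeomorphism, and it commutes
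with $\sigma$. The derivative of the average along $\phi'$ is
$(\phi'_\delta-\phi'_{-\delta})/2\delta$, which is $C^1$. Hence
$\Phi\phi'_t\Phi^{-1}$ is generated by a $C^1$ vector field $Y$, and
$\sigma_*Y=-Y$.

Transport $v$, the splitting and the norms by $\Phi$. Choose a smooth
$\sigma$-invariant function $v'$ with $|v'/v-1|<\eta$. One unit of time for
$v'Y$ corresponds to between $1-\eta$ and $1+\eta$ units of time for $\phi$. By
(\ref{eq:exact}), the rates of expansion and contraction of $v'Y$ on the normal
bundle lie in $[1-\eta,\,1+3\eta]$. So $v'Y$ is Anosov by (A1).

Finally, approximate $v'Y$ in $C^1$ by a smooth field $Z$ with $\sigma_*Z=-Z$.
By (A2), $Z$ is Anosov and orbit equivalent to $\phi$, and its time-one map
satisfies the stated bounds.
\end{proof}

Homeomorphic smooth $3$-manifolds are diffeomorphic \cite{Mu}. So $N/\sigma$,
with its new smooth structure, is diffeomorphic to $M$. Since $\eta$ is
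arbitrary, the case $N=M\sqcup M$ proves Theorem \ref{th:rates}.

\section{Proof of Theorem \ref{th:sol}}

\subsection{From the metric to the flow}

We use the method of quadratic forms; compare \cite{Wo}. Recall that
$D={\rm diag}(0,1,-1)$.

\begin{lem}\label{lem:cone}
There is $\e_1>0$ with the following property. Let $V$ be a smooth vector field
and $P$ a smooth symmetric $2$-tensor on a closed Riemannian $3$-manifold.
Suppose that at each point, in some orthonormal frame $e_0,e_1,e_2$,
\[
|V-e_0|+|\nabla V-D|+|P-D|+|\nabla_VP|\leq\e_1 .
\]
Then $V$ is Anosov.
\end{lem}

\begin{proof}
Let $w$ be a vector transported by the flow, and write $w=u+fV$ with $u\perp V$.
From $\nabla_Vw=\nabla_wV$ we get $\nabla_Vu=\nabla_uV-(Vf)V$. Also
\[
\langle\nabla_Vu,V\rangle=-\langle u,\nabla_VV\rangle=O(\e_1)|u| .
\]
Hence $\nabla_Vu=Du+O(\e_1)|u|$. For small $\e_1$, the form $P$ has signature
$(1,1)$ on $V^\perp$, and
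\[
\frac{d}{dt}P(u,u)=2|u|^2+O(\e_1)|u|^2\geq|u|^2\geq\tfrac12|P(u,u)| .
\]
So the cone $\{P\geq0\}$ in the normal bundle is strictly invariant, and its
vectors grow at a uniform exponential rate. The same holds for $\{P\leq0\}$ in
backward time. By the cone criterion, the action on the normal bundle is
uniformly hyperbolic. Now apply (A1).
\end{proof}

Let $g$ be $\e_0$-pinched around Sol. On the double cover which orients the
Ricci line field, take $V=\xi$ and let $P$ be the symmetric part of $\nabla\xi$.
By (\ref{eq:solxi}) and Section \ref{sec:frames}, Lemma \ref{lem:cone} applies
when $\e_0$ is small. So the Ricci line field is Anosov, and (1) implies (2).
Clearly (3) implies (1).

\subsection{From the flow to the metric}

Assume (2). Take $Z$ and $\psi$ from Proposition \ref{prop:smooth}, and regard
$E^u$ and $E^s$ as subbundles of $Q=TN/\RR Z$. In this subsection, the constants
in $O(\eta)$ are universal.

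We first make the rate nearly constant along orbits. For $0\neq e\in E^u$, put
$\ell(t)=\log(|D\psi_te|/|e|)$. Then $|\ell(t)-t|\leq4\eta|t|+C_\psi$. Fix a smooth
compactly supported function $\rho\geq0$ of integral one, and let
$\rho_R(t)=R^{-1}\rho(t/R)$. Define a new continuous norm on $E^u$ by
\[
\log\|e\|=\int\rho_R(t)\log|D\psi_te|\,dt .
\]
Its rate $\lambda=\frac{d}{dt}\big|_{t=0}\log\|D\psi_te\|$ satisfies
\[
Z^j\lambda=(-1)^{j+1}\int\rho_R^{(j+1)}(t)\,\ell(t)\,dt\qquad(j\geq0).
\]
These functions are continuous. If $\ell(t)$ is replaced by $t$, the right side
equals $1$ for $j=0$ and $0$ for $j\geq1$. So for large $R$,
\begin{equation}\label{eq:lambda}
\lambda=1+O(\eta),\qquad Z^j\lambda=O(\eta)\quad(1\leq j\leq3).
\end{equation}

Now let $e$ be the unit section of $E^u$ for this norm. It is defined up to
sign; formally, it is a section of $Q$ twisted by the orientation bundle of
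$E^u$. Its Lie derivative is $L_Ze=-\lambda e$, so all $L_Z^je$ are continuous.
We claim that $e$ can be approximated uniformly by smooth sections, together
with $L_Z^je$ for $j\leq4$. Indeed, $\int\rho_r(t)\,\psi_t^*e\,dt$ converges to
$e$ in this sense as $r\to0$. For fixed $r$, replace $e$ under the integral by a
uniformly close smooth section. The result is smooth. Its Lie derivatives change
little, since they can be moved onto $\rho_r$.

Lift such an approximation to a smooth vector field $U$ on $N$, defined up to
sign, and put $S=\sigma_*U$. Then $Z,U,S$ is a frame, and
\[
[Z,U]=a_{11}U+a_{12}S+k_1Z,\qquad [Z,S]=a_{21}U+a_{22}S+k_2Z .
\]
For the exact sections $e$ and $\sigma_*e$, the matrix $a=(a_{ij})$ would be
${\rm diag}(-\lambda,\lambda\circ\sigma)$. By the Leibniz rule, $Z^ja$ depends
continuously on the first $j+1$ Lie derivatives of the two sections. So by
(\ref{eq:lambda}), a good enough approximation gives
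\begin{equation}\label{eq:a}
a={\rm diag}(-1,1)+O(\eta),\qquad Z^ja=O(\eta)\quad(1\leq j\leq3).
\end{equation}

We have no estimate for derivatives across the flow, and none is needed. Let
$g_\delta$ be the metric with orthonormal frame
\[
E_0=Z,\qquad E_1=\delta U,\qquad E_2=\delta S .
\]
It does not depend on the signs, and it is $\sigma$-invariant. So it descends to
$N/\sigma\cong M$. Write $[U,S]=k_3U+k_4S+k_5Z$. Then
\begin{eqnarray*}
[E_0,E_i]&=&a_{i1}E_1+a_{i2}E_2+\delta k_iE_0\qquad(i=1,2),\\
{}[E_1,E_2]&=&\delta k_3E_1+\delta k_4E_2+\delta^2k_5E_0 .
\end{eqnarray*}
The functions $a_{ij}$ and $k_i$ are smooth and independent of $\delta$. Each
derivative along $E_1$ or $E_2$ brings a factor $\delta$. Together with
(\ref{eq:a}), this shows that for small $\delta$ the structure functions are
within $O(\eta)$ of (\ref{eq:sol}), up to three derivatives. Thus $g_\delta$ is
$O(\eta)$-pinched around Sol. This proves (3).

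It remains to identify the Ricci line field of $g_\delta$. Let $\xi$ be its unit
section on $N$ which is close to $Z$, and let $P$ be the symmetric part of
$\nabla\xi$. In the frame $E_i$, both $\nabla\xi$ and $\nabla Z$ equal
$D+O(\eta)$. Moreover $\xi-Z$ and $\nabla_\xi P$ are $O(\eta)$, and $\nabla P$
is universally bounded. For small $\eta$, Lemma \ref{lem:cone} applies to every
field $(1-s)Z+s\xi$ with $0\leq s\leq1$. By (A2), all their flows are orbit
equivalent on each component of $N$. So the flow of $\xi$ is orbit equivalent to
$\phi$, and Theorem \ref{th:sol} is proved.

\section{Proof of Theorem \ref{th:eight}}

\subsection{Absence of minimal spheres}

A metric pinched around $\HH^2\times\RR$ can have small positive curvature on
vertical planes. A surface of large area could collect a large amount of it. We
show that this cannot produce a minimal sphere.

\begin{prop}\label{prop:nosphere}
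There is $\e_2>0$ with the following property. Suppose a closed Riemannian
$3$-manifold $M$ has a unit vector field $\xi$ such that
\begin{equation}\label{eq:almostproduct}
|\nabla\xi|\leq\e_2,\qquad
\bigl|\sec(n^\perp)+\langle n,\xi\rangle^2\bigr|\leq\e_2
\quad\mbox{for all unit vectors } n .
\end{equation}
Then $M$ contains no immersed minimal $2$-sphere.
\end{prop}

Write $\e=\e_2$, and suppose that $\Sigma$ is such a sphere. Let $n$ be its unit
normal, $A$ its second fundamental form, and $K$ its Gauss curvature. Put
\[
\nu=\langle n,\xi\rangle,\qquad q=\nu^2+\tfrac12|A|^2,\qquad
H=\{|\nu|\geq\tfrac12\}\subset\Sigma .
\]
The Gauss equation gives $|K+q|\leq\e$, so $K^-:=\max(-K,0)\leq q+\e$. The set
$H$ is not empty, because the tangential part $\xi^T$ has a zero. Let $H_r$ be
the closed intrinsic $r$-neighborhood of $H$. All constants $c,C$ in this
subsection are universal.

We need the classical estimate of area in geodesic polar coordinates. Consider a
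minimizing geodesic from a finite subset of a surface. The area density $J$
along it satisfies $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Write
\begin{equation}\label{eq:jacobi}
J(r)=J_0(r)+\int_0^r(r-t)\,K^-J\,dt .
\end{equation}
Then $J_0$ is concave and $J_0\leq J$. Since $J_0(r)/r$ is non-increasing,
\begin{equation}\label{eq:concave}
J_0(r)\leq r\quad(r\geq0),\qquad
J_0(r)\leq 2r\int_0^1J\,dt\quad(r\geq1).
\end{equation}

\begin{lem}\label{lem:local}
$\displaystyle\Area(H_1)\leq C\int_{H_3}(q+\e)$.
\end{lem}

\begin{proof}
Since $M$ may be collapsed, we lift to tangent spaces. Fix $p\in M$, and let
$B_r$ be the ball of radius $r$ in $T_pM$. For small $\e$, the map $\exp_p$ is a
local diffeomorphism on $B_{10}$. The pulled back metric has bounded curvature,
and its injectivity radius is bounded below on $B_5$. So there it has harmonic
charts of definite size with $C^{1,\alpha}$ bounds \cite{JK}. Let
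$\tilde\Sigma$ be the pullback of $\Sigma$ under $\exp_p$. It is a properly
immersed minimal surface in $B_{10}$, and it maps to $\Sigma$ by a local
isometry. Denote its intrinsic discs by $\Delta(x,r)$.

Let $x\in\tilde\Sigma$ lie over $B_2$, with $|\nu(x)|\geq\frac12$. We claim that
\begin{equation}\label{eq:quantum}
\int_{\Delta(x,1)}q\geq c .
\end{equation}
The argument is that of Choi and Schoen \cite{CS}. Let $y$ maximize
$(1-d(x,y))\,|A|(y)$ on $\Delta(x,1)$. If the maximum is at most $1$, then
$|A|\leq2$ and $|\nabla\nu|\leq3$ on $\Delta(x,\frac12)$. So a disc of definite
radius about $x$ is a graph on which $|\nu|\geq\frac14$, and (\ref{eq:quantum})
follows. Otherwise $a=|A|(y)>1$, and $|A|\leq2a$ on
$\Delta(y,\frac1{2a})\subset\Delta(x,1)$. Multiply lengths by $a$. A disc of
definite radius about $y$ is then a minimal graph, with a $C^{2,\alpha}$ bound
by Schauder estimates. So the rescaled $|A|$ is at least $\frac12$ on a smaller
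disc of definite radius. As $\int|A|^2$ is scale invariant, (\ref{eq:quantum})
follows again.

Among the points $x$ as above, choose a maximal set $x_1,\dots,x_k$ with mutual
intrinsic distances at least $2$. By (\ref{eq:quantum}), $ck$ is at most the
integral of $q$ over the disjoint discs $\Delta(x_i,1)$. Put
$W=\bigcup_i\Delta(x_i,3)$. By (\ref{eq:jacobi}) and (\ref{eq:concave}),
\[
\Area(W)\leq 9\pi k+\frac92\int_WK^-\leq C\int_W(q+\e).
\]
The set $W$ contains the part of $\tilde\Sigma$ lying over both $B_1$ and $H_1$.
It is contained in the part lying over both $B_5$ and $H_3$.

Now integrate over $p\in M$. Reversing geodesics shows that, for $r\leq5$ and
any function $f\geq0$ on $\Sigma$,
\[
\int_M\Bigl(\int_{\tilde\Sigma\ {\rm over}\ B_r}f\Bigr)dp
=\int_\Sigma f(x)\,V_r(x).
\]
Here $V_r(x)$ is the volume of the $r$-ball of $T_xM$ in the pulled back metric.
Both $V_1$ and $V_5$ lie between two positive universal constants. The lemma
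follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nosphere}]
On $\{|\nu|<1\}$, the unit field $e=\xi^T/|\xi^T|$ satisfies
\[
K={\rm div}\,Y,\qquad Y=\nabla_ee-({\rm div}\,e)\,e ,
\]
with all derivatives taken in $\Sigma$. We have $|\nabla\xi^T|\leq|\nu||A|+\e$.
Hence $|Y|\leq C(q+\e)$ outside $H$.

For $R\geq1$, let $F=\exp(-d(\cdot,H)/R)$. The Lipschitz function $1-F$ vanishes
on $H$, and $|\nabla F|\leq F/R$. By the Gauss--Bonnet formula and integration
by parts,
\[
4\pi=\int_\Sigma FK+\int_{\Sigma\setminus H}\langle\nabla F,Y\rangle
\leq-\int_\Sigma Fq+\e\int_\Sigma F+\frac CR\int_\Sigma F(q+\e).
\]
Fix a universal $R$ with $C/R\leq\frac12$. Then
\begin{equation}\label{eq:gb}
4\pi\leq-\frac12\int_\Sigma Fq+2\e\int_\Sigma F .
\end{equation}

To bound $\int F$, use polar coordinates around a finite subset of $H$. Multiply
(\ref{eq:jacobi}) by $e^{-r/R}$, integrate over $r\geq 1$, and apply the second
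inequality of (\ref{eq:concave}). Let the finite subset become dense in $H$.
This gives
\[
\int_\Sigma F\leq(1+2R^2)\,\Area(H_1)+R^2\int_\Sigma FK^- .
\]
Since $F\geq e^{-3}$ on $H_3$, Lemma \ref{lem:local} yields
$\int F\leq C_1\int F(q+\e)$ for a universal $C_1$. If $\e<1/(8C_1)$, then
$\int F\leq2C_1\int Fq$, and the right side of (\ref{eq:gb}) is negative. This
is a contradiction.
\end{proof}

\subsection{The geometries $\Sol$, $\HH^2\times\RR$ and $\SL$}

We prove (3), beginning with asphericity. Pass to a double cover if necessary,
so that $\xi$ is a vector field. For $X=\Sol$, its flow is Anosov by Theorem
\ref{th:sol}. The weak stable foliation has no compact leaf, so the manifold is
aspherical by Novikov's theorem.

For $X=\HH^2\times\RR$, condition (\ref{eq:almostproduct}) holds when $\e_0$ is
small. For $X=\SL$, multiply lengths along $\xi$ by a constant $\tau$. This
turns the model into $X_\tau$, which satisfies (\ref{eq:almostproduct}) with
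$\e_2/2$ for some fixed small $\tau$. The quantities in
(\ref{eq:almostproduct}) for the new metric are continuous functions of
$\Ric,\xi,\nabla\xi,\nabla^2\xi$ for the old one. So the new metric satisfies
(\ref{eq:almostproduct}) when $\e_0$ is small.

A closed $3$-manifold which is not aspherical has $\pi_2\neq0$ or finite
$\pi_1$. In the first case, every metric on it has an immersed minimal sphere,
by Meeks and Yau \cite{MY}. In the second case, its universal cover is $S^3$
\cite{Pe}, and every metric on $S^3$ has an embedded minimal sphere, by Simon
and Smith \cite{Sm}. Proposition \ref{prop:nosphere} excludes both cases.

We turn to the non-geometric examples. For Sol, apply Theorem \ref{th:sol} to
the Anosov flow of Franks and Williams \cite{FW}. Its manifold consists of two
hyperbolic pieces glued along an incompressible torus, so it is not geometric.

For the other two geometries, fix a hyperbolic one-holed torus with geodesic
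boundary. In its interior, fix a non-separating simple closed geodesic $\gamma$
of length $l$, and a collar $\{|r|\leq w\}$ around $\gamma$. We first build
closed $X_\tau$-manifolds whose regular fibres have arbitrarily large length
$L$.

For $\tau=0$, multiply the double of the one-holed torus by a circle of length
$L$. For $\tau=1$, cap the one-holed torus by a hyperbolic disc with two cone
points, of orders $k$ and $k+1$. Over this orbifold take the Seifert manifold
with invariants $(k,1)$ and $(k+1,-1)$. Its Euler number is $\pm1/(k(k+1))$. It
has an invariant connection form $\alpha$, scaled so that $d\alpha$ is the area
form of the base. The sum of the base metric and $\alpha^2$ is locally isometric
to $X_1$, and $L$ is $k(k+1)$ times the area of the base. By adding a closed
form from the base to $\alpha$, we arrange that the horizontal lifts of $\gamma$
close up.

In both cases, the metric over the collar is (\ref{eq:xtau}) on
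$[-w,w]\times(\RR/l\ZZ)\times(\RR/L\ZZ)$. In this formula, replace $dx$ by
\[
dx+\zeta(r)\,\frac lL\,dz ,
\]
where $\zeta$ is a fixed smooth function equal to $0$ near $-w$ and to $1$ near
$w$. Near $r=w$, the new metric is the pullback of the old one by the Dehn twist
$(x,z)\mapsto(x+lz/L,\,z)$. Regluing that end by this twist gives a smooth
metric on a closed orientable manifold. It is $O(1/L)$-pinched around $X_\tau$.

The gluing torus is incompressible. Its complement has a unique Seifert
fibration, and the fibres on its two sides no longer match. So the manifold is
neither Seifert fibred nor hyperbolic. Its fundamental group is not virtually
solvable, so it is not a Sol manifold either.

\subsection{The remaining five geometries}

For (2), any metric multiplied by a large constant is pinched around $\EE^3$.
Next, $M$ has a contact form $\alpha$ \cite{Ma}. Let $R_\alpha$ be its Reeb
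field. Choose a metric on $\ker\alpha$ with area form $d\alpha$, and local
oriented orthonormal frames $e_1,e_2$. Declare $E_0=\delta^2R_\alpha$,
$E_1=\delta e_1$ and $E_2=\delta e_2$ to be orthonormal. Then $c_{12}^0=-1$. All
other structure functions $c_{ij}^k$ with $i<j$, and all derivatives, are
$O(\delta)$. So $M$ is pinchable around Nil.

For (1), pinching around $S^3$ gives positive Ricci curvature, and Hamilton's
theorem \cite{Ham} applies. Pinching around $\HH^3$ gives negative sectional
curvature. Then $M$ is aspherical and $\pi_1(M)$ contains no $\ZZ^2$, so $M$ is
hyperbolic \cite{Pe}.

Now let $g$ be $\e_0$-pinched around $S^2\times\RR$. Then $|\nabla\xi|=O(\e_0)$,
and $\Ric(u,u)=1-\langle u,\xi\rangle^2+O(\e_0)$ for unit vectors $u$. Suppose a
geodesic of length $10$ starts with $\langle u,\xi\rangle^2\leq\frac12$. Then
$\Ric\geq\frac14$ in its direction throughout. Since $\pi\sqrt8<10$, Myers'
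argument shows that it is not minimizing. It follows that two minimizing
geodesics of length $10$ cannot leave a point at a right angle.

If $\pi_1(M)$ is infinite, the universal cover contains a line. A shortest path
from a point to this line meets it at a right angle. So every point is within
distance $10$ of the line, and $\pi_1(M)$ is virtually cyclic. By
geometrization, $M$ has geometry $S^2\times\RR$ in this case, and geometry $S^3$
if $\pi_1(M)$ is finite.

Conversely, every spherical space form is a quotient of $S^3$ by a subgroup of
$U(2)$ \cite{Sc}. So it carries the Berger metrics, given locally by
\[
dr^2+\cos^2r\,dx^2+(dz+\tau\sin r\,dx)^2 .
\]
These are $O(\tau)$-pinched around $S^2\times\RR$. This completes the proof of
Theorem \ref{th:eight}.

\section{Future problems}\label{sec:future}

\begin{enumerate}
\item Which aspherical manifolds are pinchable around $\HH^2\times\RR$? Every
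bundle over the circle with fibre of genus at least two is: take $L^2dt^2+h_t$,
with $h_t$ a path of hyperbolic metrics and $L$ large. Must a pinchable
hyperbolic manifold have positive first Betti number, up to a double cover?
\item Is any closed hyperbolic manifold pinchable around $\SL$?
\item Let $M$ carry an Anosov flow but no Sol structure. How fast must the
diameter of a metric $\e$-pinched around Sol grow as $\e\to0$? Does the rate
detect transitivity?
\end{enumerate}

\end{document}
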